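\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\eps{\varepsilon}
\def\fatC{\mathbf{C}}
\def\cZ{\mathcal{Z}}
\def\cU{\mathcal{U}}
\def\cG{\mathcal{G}}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[The hybrid Weyl bound for class group $L$-functions]{The hybrid Weyl bound for class group $L$-functions and restriction to Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

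\begin{abstract}
For a real or imaginary quadratic field $K$ of discriminant $D$ we prove that
$$\sum_{\chi}|L_K(1/2+it,\chi)|^2\ll_\eps (|D|T)^\eps\big(|D|^{1/2}+|D|^{1/3}T^{2/3}\big),\qquad T=|t|+2,$$
where $\chi$ runs over the class group characters. Hence every class group $L$-function satisfies the Weyl bound $(|D|T^2)^{1/6+\eps}$ in its full analytic conductor once $T\geq |D|^{1/4}$. The same holds for ring class characters. The main tool is a restriction estimate for exponential sums at points which are well spaced only on average. We also obtain a hybrid Weyl bound for Maass forms twisted by class group characters.
\end{abstract}
\maketitle

\section{Introduction}
We study the size of class group $L$-functions on the critical line when the discriminant and the height grow together. Our main result is a second moment estimate which gives the Weyl exponent in both parameters at once, provided that the height is at least the fourth root of the discriminant. All results are unconditional.

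\subsection{Class group $L$-functions}
Let $D\equiv0,1 \pmod 4$ be a non-square integer, let $K=\Q(\sqrt D)$, and let $\Cl(D)$ be the narrow class group of the order of discriminant $D$. A character $\chi$ of $\Cl(D)$ is \emph{primitive} if it does not factor through the narrow class group of a larger order. For fundamental $D$ every character is primitive. The Hecke $L$-function $L_K(s,\chi)$ of a primitive character has degree two and conductor $|D|$. At $s=1/2+it$ its analytic conductor is of size
$$\fatC:=|D|T^2,\qquad T:=|t|+2.$$
We write $A\preceq B$ for $A\ll_\eps\fatC^\eps B$. The convexity bound is $L_K(1/2+it,\chi)\preceq\fatC^{1/4}$, and the \emph{Weyl bound} is the same statement with exponent $1/6$.

Duke, Friedlander and Iwaniec \cite{DFI95} evaluated the second moment of this family for fixed $t$ as $D\to-\infty$. Uniformity in $t$ was taken up by Nordentoft \cite{No}, whose bounds for fundamental $D$ read
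\begin{equation}\label{old}
L_K(1/2+it,\chi)\preceq |D|^{1/4}T^{1/3},\qquad \sum_\chi|L_K(1/2+it,\chi)|^2\preceq|D|^{1/2}T^{2/3}.
\end{equation}

\subsection{The restriction problem}
For fundamental $D<0$, Hecke's formula \cite[(22.58)]{IK} and orthogonality give
\begin{equation}\label{hecke}
\sum_\chi|L_K(1/2+it,\chi)|^2\asymp\frac{|\Cl(D)|}{|D|^{1/2}}\,|\zeta(1+2it)|^2\sum_{\fa\in\Cl(D)}|E(z_\fa,1/2+it)|^2,
\end{equation}
where $E$ is the Eisenstein series for $\SL_2(\Z)$ and the $z_\fa$ are the Heegner points. The bounds \eqref{old} come from inserting the estimate $E(z,1/2+it)\ll_\eps y^{1/2}T^{1/3+\eps}$ on the fundamental domain, a uniform version of a theorem of Blomer \cite{Bl}. Nordentoft conjectured that the factor $T^{1/3}$ can be removed.

A pointwise estimate allows $E$ to be extremal at all Heegner points simultaneously. We rule this out by treating the last sum in \eqref{hecke} as a restriction norm and using the spacing of the points.

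\subsection{Statement of results}
\begin{thm}\label{main}
For every non-square discriminant $D$ and every $t\in\R$,
$$\sum_{\substack{\chi\in\widehat{\Cl(D)}\\ \chi\ \mathrm{primitive}}}|L_K(1/2+it,\chi)|^2\preceq|D|^{1/2}+|D|^{1/3}T^{2/3}.$$
\end{thm}

Keeping a single term gives the following.

\begin{cor}\label{weyl}
For every primitive character $\chi$ of $\Cl(D)$,
$$L_K(1/2+it,\chi)\ll_\eps\begin{cases}(|D|T^2)^{1/6+\eps}&\text{if }T\geq|D|^{1/4},\\ |D|^{1/4+\eps}&\text{if }T\leq|D|^{1/4}.\end{cases}$$
\end{cor}

\begin{cor}\label{appl}
\textup{(i)} If $F$ is a cubic field of discriminant $D$ and $T\geq|D|^{1/4}$, then $\zeta_F$ satisfies the Weyl bound $\zeta_F(1/2+it)\ll_\eps(|D|T^3)^{1/6+\eps}$.

\textup{(ii)} If $D<0$ is fundamental, then
$$\frac1{|\Cl(D)|}\sum_{\fa}|E(z_\fa,1/2+it)|^2\preceq1+T^{2/3}|D|^{-1/6}.$$
\end{cor}

Part (ii) confirms Nordentoft's conjecture in mean square over the Heegner points of any fundamental discriminant $D\leq-T^4$.

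For $|t|\leq|D|$, Theorem \ref{main} rests on the next result, which involves no arithmetic.

\begin{thm}\label{restr}
Let $\phi(z,u)$ be real-valued and analytic near the origin of $\R^2\times\R$, and assume that at the origin
\begin{equation}\label{curv}
\partial_u\nabla_z\phi\ \text{ and }\ \partial_u^2\nabla_z\phi\ \text{ are linearly independent.}
\end{equation}
Then there is $\delta>0$ with the following property. Let $t\geq2$, $1\leq M\leq t$ and $H\geq1$. Let $\cU\subset(-\delta,\delta)$ be $1/M$-separated and put
$$F(z)=\sum_{u\in\cU}b_ue^{it\phi(z,u)},\qquad |b_u|\leq M^{-1/2}.$$
If $\cZ$ is a finite subset of the disc $|z|\leq\delta$ such that
\begin{equation}\label{pairs}
\#\{(z,z')\in\cZ^2:0<|z-z'|\leq r\}\leq H^2r^2\quad\text{for all }r>0,
\end{equation}
then
$$\sum_{z\in\cZ}|F(z)|^2\ll_\phi(\log t)^{3/2}\big(H+H^{2/3}t^{2/3}+t\big).$$
\end{thm}

For $|t|\geq|D|$ we use instead the modularity of the theta series $\theta_\chi$ attached to $\chi$. Finally, the spacing of Heegner points also has a consequence for cusp forms.

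\begin{thm}\label{RS}
Let $D<0$ be fundamental, let $\chi$ be a character of $\Cl(D)$, and let $\varphi$ be a Hecke--Maass cusp form for $\SL_2(\Z)$ with spectral parameter $t$. Then
$$L(1/2,\varphi\times\theta_\chi)\preceq|D|^{1/2}+|D|^{1/3}T^{2/3}+T.$$
For $|D|^{1/4}\leq T\leq|D|$ this is the Weyl bound $(D^2T^4)^{1/6+\eps}$.
\end{thm}

\subsubsection{Comparison with earlier hybrid bounds}
For fixed $D$ the exponent $1/3$ in $T$ is contained in work of S\"ohne \cite{So}. Subconvexity in $D$ is due to Duke, Friedlander and Iwaniec \cite{DFI02}, and in $\fatC$ to Michel and Venkatesh \cite{MV}. The exponent $1/4-1/160$ of Wu, which is used in \cite{No}, was recently lowered to $1/4-1/120$ by Yang \cite{Ya}.

Stronger bounds follow from the recent preprints on the quasi-Riemann hypothesis. By the Borel--Carath\'eodory and Phragm\'en--Lindel\"of theorems, a zero-free half-plane $\operatorname{Re}s>B$ gives $L_K(1/2+it,\chi)\preceq\fatC^{B/2-1/4}$. Liu \cite{Liu}, extending \cite{OAI}, obtains a value of $B$ slightly below $7/8$ for finite order Hecke characters of all number fields. The value $7/8$ gives the Burgess bound $\fatC^{3/16}$, whereas the Weyl bound would require $B=5/6$. Corollary \ref{weyl} improves on the Burgess bound as soon as $T>|D|^{1/6}$, and its proof does not use these preprints. For bounded $t$ it gives only the convexity bound.

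\begin{remark}
The spacing estimate we need is Linnik's basic lemma, for which we follow \cite{ELMV}. Liu, Masri and Young \cite{LMY} used $L^4$-norms to restrict Maass forms of large level to Heegner points. The proof of Theorem \ref{restr} combines H\"ormander's proof of the Carleson--Sj\"olin inequality \cite{Ho} with a Stein--Tomas argument on small discs, in the spirit of \cite{Sog}. The exponent $2/3$ also appears in the weighted restriction estimates of \cite{CIW}, which involve the largest mass of a tube. Condition \eqref{pairs} allows clusters, and we handle them by a stopping time.

For fixed level the estimate of Section \ref{large} goes back to Good \cite{Go}, and the underlying second moment is that of Jutila and Motohashi \cite{JM}. Our proof, which thickens a period and applies Bessel's inequality, follows an idea of Bernstein and Reznikov \cite{BR}.
\end{remark}

\begin{remark}
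For $D>0$ the gamma factors in Hecke's formula have size $T^{1/2}$. One must therefore use the oscillation of $E$ along closed geodesics, which a sup norm bound does not detect. We work with lattice sums, treat both signs of $D$ together, and make no use of \eqref{old}.
\end{remark}

\section{From restriction bounds to subconvexity}
In this section we reduce Theorem \ref{main} to two propositions and deduce the first from Theorem \ref{restr}. Put $G=\SL_2(\R)$, $\Gamma=\SL_2(\Z)$, $e(x)=e^{2\pi ix}$ and
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad \bar n(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix}.$$
We freely use the first and second derivative tests for oscillatory integrals with amplitudes of bounded variation \cite[Chapter VIII]{St}.

\subsection{Quadratic orders}
Let $\mathcal Q_D$ be the set of primitive integral binary quadratic forms of discriminant $D$, positive definite if $D<0$. We identify $\Cl(D)$ with the set of $\Gamma$-classes in $\mathcal Q_D$ and write $h$ for its order. Let $\Aut(Q)$ be the stabilizer of $Q$ in $\Gamma$. For $D>0$ let $\epsilon_D>1$ be the fundamental unit of norm one of the order. The class number formula gives $h\preceq|D|^{1/2}$ for $D<0$ and $h\log\epsilon_D\preceq D^{1/2}$ for $D>0$.

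For any character $\chi$ of $\Cl(D)$ and $n\geq1$ define the real number
$$\lambda_\chi(n)=\sum_{[Q]}\chi(Q)\,\#\big(\{v\in\Z^2:Q(v)=n\}/\Aut(Q)\big).$$
This is the sum of $\chi$ over the invertible integral ideals of norm $n$ in the order $\cO$ of discriminant $D$. If $\chi$ is primitive, then $L_K(s,\chi)=\sum_n\lambda_\chi(n)n^{-s}$. To see this we need only check that the Euler factor of the right-hand side is $1$ when $p$ divides the conductor of $\cO$. Let $\cO'$ be the order of discriminant $D/p^2$. The non-units of $\cO_p$ form the set $p\cO'_p$. It is stable under the units of $\cO'_p$, on which $\chi$ is non-trivial, so the contribution of the non-units cancels.

\subsection{Reduction to exponential sums}
Let $V$ be smooth and supported in $[1,2]$, with $V^{(j)}\ll_j1$. For $t\geq2$ and $1/2\leq X\preceq|D|^{1/2}t$ put
$$S_\chi(X)=\sum_n\lambda_\chi(n)n^{-1/2+it}V(n/X).$$

\begin{prop}\label{propA}
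We have $\sum_\chi|S_\chi(X)|^2\preceq|D|^{1/2}+|D|^{1/3}t^{2/3}+t$, where the sum is over all characters of $\Cl(D)$.
\end{prop}

\begin{prop}\label{propB}
If $t\geq|D|$, then $\sum_\chi|S_\chi(X)|^2\preceq|D|^{1/3}t^{2/3}$, where the sum is over the primitive characters with $\chi^2\neq1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} assuming Propositions \ref{propA} and \ref{propB}]
By genus theory there are $O(|D|^\eps)$ primitive characters with $\chi^2=1$. For each of them $L_K(s,\chi)$ is a product of two Dirichlet $L$-functions whose conductors have product $|D|$. Petrow and Young \cite{PY} proved that
\begin{equation}\label{PY}
L(1/2+it,\psi)\ll_\eps(qT)^{1/6+\eps}
\end{equation}
for every primitive Dirichlet character $\psi$ modulo $q$. So these characters contribute $\preceq|D|^{1/3}T^{2/3}$.

For the other characters $L_K(s,\chi)$ is entire, and by conjugation we may take $t\geq0$. Apply the approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK} and a smooth dyadic partition. Up to an error $O(1)$, this bounds $|L_K(1/2+it,\chi)|$ by $O(\log\fatC)$ sums $|S_\chi(X)|$. The weights $V$ depend on $\chi$ only through the gamma factor, for which there are at most two possibilities. If $t<2$, we absorb $(n/X)^{i(t-2)}$ into $V$ and replace $t$ by $2$. Now use Proposition \ref{propB} when $t\geq|D|$. When $t\leq|D|$ use Proposition \ref{propA} and $t\leq|D|^{1/3}t^{2/3}$.
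\end{proof}

\begin{proof}[Proof of Corollary \ref{appl}]
For cyclic $F$, part (i) follows from \eqref{PY}. Otherwise class field theory gives $\zeta_F(s)=\zeta(s)L_K(s,\chi)$ with $\chi$ a primitive cubic character of $\Cl(D)$, and we apply \eqref{PY} and Corollary \ref{weyl}. Part (ii) follows from Theorem \ref{main}, \eqref{hecke}, the bound $1/\zeta(1+2it)\ll\log T$, and Siegel's (ineffective) bound $h\gg_\eps|D|^{1/2-\eps}$.
\end{proof}

\subsection{The spacing of quadratic forms}
We quote \cite[Proposition 3.4]{ELMV} for the ternary form $\disc=b^2-4ac$. Let $a_1x^2+a_2xy+a_3y^2$ be integral and non-degenerate, and let $f^2$ be the largest square dividing $(a_1,a_2,a_3)$. Then the number of embeddings of this form into $(\Z^3,\disc)$, modulo $\mathrm{SO}_{\disc}(\Z)$, is $\ll_\eps f\max_i|a_i|^\eps$.

\begin{lemma}\label{linnik}
For $0<M\ll|D|$, the number of $\Gamma$-orbits of pairs $(Q,Q')\in\mathcal Q_D^2$ with $Q'\neq\pm Q$ and $|\disc(Q-Q')|\leq M$ is $\preceq M$.
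\end{lemma}
\begin{proof}
Put $m=\disc(Q-Q')$. Then
$$\disc(xQ+yQ')=Dx^2+(2D-m)xy+Dy^2.$$
This form has discriminant $m(m-4D)=16\Res(Q,Q')$. The resultant is non-zero, because $Q$ and $Q'$ are irreducible over $\Q$ and not proportional. Hence the form is non-degenerate and $m\neq0$. The image of $\Gamma$ has finite index in $\mathrm{SO}_{\disc}(\Z)$, so the number of orbits is $\preceq\sum_{f^2\mid D}f\cdot M/f^2\preceq M$.
\end{proof}

We next attach to $D$ a finite set of points of $G$. Let $q_0=(x^2+y^2)/2$ if $D<0$ and $q_0=xy$ if $D>0$, and put $Q_g=|D|^{1/2}q_0\circ g^{-1}$ for $g\in G$. In each class fix a form $Q$ and an element $g_Q$ with $Q_{g_Q}=Q$.

If $D<0$, put $J=\rho=1$ and let $\kappa$ be the constant $1/|\Aut(Q)|$, which depends only on $D$. If $D>0$, put $J=\lceil\log\epsilon_D\rceil$ and $\rho=\epsilon_D^{2/J}$. Then $\log\rho\asymp1$ and $g_Q^{-1}\Aut(Q)g_Q=\{\pm a(\rho^{Ji}):i\in\Z\}$. Fix a non-negative $\psi\in C_c^\infty(\R)$ whose integer translates sum to $1$, and set
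$$\kappa(x,y)=\tfrac12\psi\big(\log(x/y)/\log\rho\big)\qquad(xy>0).$$
In both cases
\begin{equation}\label{partition}
\sum_{0\leq j<J}\ \sum_{\gamma\in\Aut(Q)}\kappa\big((g_Qa(\rho^j))^{-1}\gamma v\big)=1\qquad\text{whenever }Q(v)>0.
\end{equation}

There are $hJ\preceq|D|^{1/2}$ elements $g_Qa(\rho^j)$ with $0\leq j<J$. Multiply each on the left by an element of $\Gamma$ so that it takes the form $g=n(x)a(y)k$, with $|x|\leq1/2$, $y\geq\sqrt3/2$ and $k\in\mathrm{SO}(2)$. Call the resulting set $\cG$. Since $Q_g(1,0)$ is a non-zero integer of size $O(|D|^{1/2}/y)$, we have $y\ll|D|^{1/2}$. Thus $\cG$ is a disjoint union of $O(\log|D|)$ sets $\cG_Y\subset a(Y)\Omega$, where $Y$ is a power of $2$ and $\Omega\subset G$ is a fixed compact set. For $g\in\cG_Y$ the forms
$$q_g:=q_0\circ g^{-1}a(Y)$$
lie in a fixed compact part of the surface $\mathcal S$ of real forms of discriminant $D/|D|$.

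\begin{lemma}\label{spacing}
The map $g\mapsto q_g$ on $\cG_Y$ has fibres of size $O(1)$. For every $r>0$, its image contains $\preceq|D|r^2$ pairs of distinct forms at distance at most $r$.
\end{lemma}
\begin{proof}
If $q_g=q_{g'}$, then $g$ and $g'$ come from the same class, say with indices $j$ and $j'$. For $D<0$ they are equal. For $D>0$ we get $g^{-1}g'=\pm a(\rho^i)$ with $i\equiv j'-j\pmod J$. As $g^{-1}g'\in\Omega^{-1}\Omega$, we have $i=O(1)$. This proves the first claim.

The second claim is trivial for $r\gg1$, so we may assume that $q_{g'}\neq\pm q_g$ for all pairs counted. Each pair satisfies
$$\disc(Q_g-Q_{g'})=|D|\disc(q_g-q_{g'})\ll|D|r^2.$$
By Lemma \ref{linnik} it suffices to show that a $\Gamma$-orbit contains $O(\log|D|)$ of the pairs $(Q_g,Q_{g'})$. Represent the orbit by $(Q,Q')$, where $Q$ is the fixed form of its class, and suppose that $(Q_g,Q_{g'})=(Q\circ\gamma^{-1},Q'\circ\gamma^{-1})$. If $D<0$, then $g$ is determined, and $\gamma$ is determined up to a group of order at most $6$.

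If $D>0$, then $g=\pm\gamma g_Qa(\rho^i)$ for some $i\in\Z$. This integer determines $g$, through its class modulo $J$. It therefore determines $\pm\gamma$ and the pair. Write
$$D^{-1/2}Q'\circ g_Q=\alpha x^2+\beta xy+\alpha'y^2,$$
so that $|\alpha\alpha'|=D^{-2}|\Res(Q,Q')|\geq D^{-2}$. The form
$$\alpha\rho^ix^2+\beta xy+\alpha'\rho^{-i}y^2=q_0\circ g'^{-1}g$$
has bounded coefficients. Hence $|\alpha'|\ll\rho^i\ll1/|\alpha|$, which leaves $O(\log D)$ values of $i$.
\end{proof}

\subsection{Proof of Proposition \ref{propA} assuming Theorem \ref{restr}}
Let $S^*_\chi(X)$ be the part of $S_\chi(X)$ coming from primitive vectors $v$. Then
$$S_\chi(X)=\sum_{d\leq\sqrt{2X}}d^{-1+2it}S^*_\chi(X/d^2).$$
By Minkowski's inequality it is enough to treat $S_\chi^*(X)$. The sum
$$S_g=\sum_{v\in\Z^2\text{ primitive}}Q_g(v)^{-1/2+it}\,V(Q_g(v)/X)\,\kappa(g^{-1}v)$$
depends only on $\Gamma g$. So orthogonality, \eqref{partition} and Cauchy--Schwarz give
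\begin{equation}\label{orth}
\sum_\chi|S^*_\chi(X)|^2\leq hJ\sum_{g\in\cG}|S_g|^2\preceq|D|^{1/2}\max_Y\sum_{g\in\cG_Y}|S_g|^2.
\end{equation}
Fix $Y$, and put $\Lambda=a(Y)^{-1}\Z^2$ and $R^2=X/|D|^{1/2}\preceq t$. Then
\begin{equation}\label{rescale}
|D|^{1/4}|S_g|=\Big|\frac1R\sum_{v\in\Lambda\text{ primitive}}W_g(v/R)\,q_g(v)^{it}\Big|,
\end{equation}
where $W_g(v)=q_g(v)^{-1/2}V(q_g(v))\kappa(g^{-1}a(Y)v)$. The functions $W_g$ are supported in a fixed annulus $\mathcal A$ and have uniformly bounded derivatives. Two non-proportional vectors of $\Lambda$ have determinant at least $1$ in absolute value. Hence the arguments of the primitive vectors in $R\mathcal A$ are separated by $\gg\min(1,R^{-2})$, uniformly in $Y$.

Suppose first that $R<1$. Then each $S_g$ has $O(1)$ terms. The primitive representations of $n$ by all classes, modulo automorphs, inject into the set of $b\bmod2n$ with $b^2\equiv D\pmod{4n}$. That set has $\ll n^\eps(n,D)^{1/2}$ elements. By \eqref{partition},
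$$\sum_g|S_g|^2\preceq X^{-1}\sum_{n\leq2X}(n,D)^{1/2}\preceq1,$$
and \eqref{orth} is $\preceq|D|^{1/2}$.

Now let $R\geq1$. We have $q(v)^{it}=|v|^{2it}e^{it\phi(q,\arg v)}$, where
$$\phi(q,u)=\log q(\cos u,\sin u).$$
This function is analytic on the open subset of $\mathcal S\times\R/2\pi\Z$ where $q(\cos u,\sin u)>0$. We claim that it satisfies \eqref{curv} at every point, in any analytic chart of $\mathcal S$. Otherwise there is a form $p\neq0$, tangent to $\mathcal S$ at $q$, such that the first two derivatives of $(p/q)(\cos u,\sin u)$ vanish at some $u_0$. Then for some $c\in\R$ the quadratic form $p-cq$ has a triple zero at $u_0$, so $p=cq$. But $q$ is not tangent to $\mathcal S$, since $\disc$ is homogeneous and $\disc q\neq0$. This proves the claim.

The pairs $(q_g,\arg v)$ with $W_g(v)\neq0$ lie in a compact subset of the domain of $\phi$ which depends only on the sign of $D$. Cover it by finitely many of the neighbourhoods supplied by Theorem \ref{restr}. Split $\cG_Y$ into $O(1)$ parts according to the position of $q_g$, and split $W_g$ by a fixed smooth partition of unity in $\arg v$. If both are fine enough, each non-zero piece lies in one neighbourhood.

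In each piece we remove the weight by Fourier inversion, keeping the restriction of $v$ to $R\mathcal A$ and to the relevant arc. The Fourier transform of the weight is $O((1+|\xi|)^{-3})$, uniformly in $g$. By Minkowski's inequality we are left to bound, uniformly in $\xi\in\R^2$,
$$\sum_g\Big|\sum_vR^{-1}|v|^{2it}e(\xi\cdot v/R)\,e^{it\phi(q_g,\arg v)}\Big|^2.$$
The coefficients no longer depend on $g$. Put $M=\min(R^2,t)$. Since $R^2\preceq t$, we can split the vectors into $\preceq1$ sets whose arguments are $1/M$-separated. By Lemma \ref{spacing}, Theorem \ref{restr} applies to each set with $H\preceq|D|^{1/2}$. It gives the bound $\preceq|D|^{1/2}+|D|^{1/3}t^{2/3}+t$. In view of \eqref{orth} and \eqref{rescale}, this proves the proposition. \qed

\section{A restriction bound for exponential sums}
In this section we prove Theorem \ref{restr}. We fix $\delta$ small in terms of $\phi$ and let implied constants depend on both. We write $B(w,r)$ for the closed disc with centre $w$ and radius $r$, and put $B=B(0,2\delta)$.

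\subsection{Two lemmas}
The first lemma is a discrete Carleson--Sj\"olin inequality.

\begin{lemma}\label{fourth}
Let $F_1,F_2,\ldots$ be the subsums of $F$ over pairwise disjoint subsets of $\cU$. Then $\int_B\big(\sum_i|F_i|^2\big)^2\ll\log t$.
\end{lemma}
\begin{proof}
Let $\omega\geq0$ be smooth, equal to $1$ on $B$ and supported in $B(0,3\delta)$. The integral is at most
\begin{equation}\label{quad}
M^{-2}\sum_{u_1,\dots,u_4\in\cU}\Big|\int\omega(z)e^{it(\phi(z,u_1)+\phi(z,u_2)-\phi(z,u_3)-\phi(z,u_4))}dz\Big|.
\end{equation}
Put $\sigma=(u_1+u_2)/2$ and $\tau=(u_1-u_2)^2/4$, and define $\sigma',\tau'$ in the same way from $u_3,u_4$. Then $\phi(z,u_1)+\phi(z,u_2)$ equals
$$\Phi(z,\sigma,\tau):=2\sum_{k\geq0}\frac{\partial_u^{2k}\phi(z,\sigma)}{(2k)!}\tau^k,$$
which is analytic near the origin. By \eqref{curv}, the Jacobian of $\nabla_z\Phi$ with respect to $(\sigma,\tau)$ is invertible there. Let $d=|\sigma-\sigma'|+|\tau-\tau'|$. For small $\delta$, the function $\Phi(z,\sigma,\tau)-\Phi(z,\sigma',\tau')$ of $z$ has gradient $\gg d$, and each of its derivatives is $\ll d$. Integration by parts bounds the integral in \eqref{quad} by
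$$\ll(1+td)^{-4}\leq(1+M|\sigma-\sigma'|)^{-2}(1+M|\tau-\tau'|)^{-2}.$$

Divide the $(\sigma,\tau)$-plane into squares $C$ of side $1/M$, and let $\nu(C)$ count the pairs $(u_1,u_2)$ falling in $C$. By Cauchy--Schwarz, \eqref{quad} is $\ll M^{-2}\sum_C\nu(C)^2$. Suppose that $j\leq M\tau<j+1$ on $C$, where $0\leq j\leq M$. Then $u_1=\sigma\pm\sqrt\tau$ lies in two intervals of length $\ll(M(j+1))^{-1/2}$, and $u_1$ determines $u_2$ up to $O(1)$ choices. Thus $\nu(C)^2\ll M/(j+1)$. There are $O(M)$ squares for each $j$, and summing over $j$ finishes the proof.
\end{proof}

The second lemma is a large sieve inequality on small discs.

\begin{lemma}\label{local}
For $1/t\leq\ell\leq\delta$ there is a function $\cE_\ell\geq0$ on $B$ with $\int_B\cE_\ell^2\ll\log t$ and the following property. For every $w\in B$ and every non-empty $\mathcal Y\subset\cZ\cap B(w,\ell)$,
$$\sum_{z\in\mathcal Y}|F(z)|^2\ll t\ell\,\cE_\ell(w)\,s(\mathcal Y),\qquad s(\mathcal Y):=\max_{z\in\mathcal Y}\sum_{z'\in\mathcal Y}(1+t|z-z'|)^{-1/2}.$$
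\end{lemma}
\begin{proof}
Divide $(-\delta,\delta]$ into $\lceil t\ell\rceil$ intervals $(u_i,u_i+\eta]$ of equal length $\eta\asymp1/(t\ell)$. For $0\leq\vartheta\leq1$ let $F_{i,\vartheta}$ be the subsum of $F$ over $u_i<u\leq u_i+\vartheta\eta$, and put
$$\cE_\ell=\sum_i\Big(|F_{i,1}|^2+\int_0^1|F_{i,\vartheta}|^2d\vartheta\Big).$$
Lemma \ref{fourth} gives $\int_B\cE_\ell^2\ll\log t$.

Let $\sum_{z\in\mathcal Y}|c_z|^2=1$ and $P(u)=\sum_zc_ze^{it(\phi(z,u)-\phi(w,u))}$. By partial summation,
\begin{align*}
\sum_zc_zF(z)&=\sum_ub_ue^{it\phi(w,u)}P(u)\\
&=\sum_i\Big(F_{i,1}(w)P(u_i+\eta)-\eta\int_0^1F_{i,\vartheta}(w)P'(u_i+\vartheta\eta)\,d\vartheta\Big).
\end{align*}
Cauchy--Schwarz and the Sobolev inequality on each interval give
\begin{equation}\label{dual}
\Big|\sum_zc_zF(z)\Big|^2\ll\cE_\ell(w)\int_{-\delta}^\delta\big(\eta^{-1}|P|^2+\eta|P'|^2\big)du.
\end{equation}

For $z,z'\in\mathcal Y$, each derivative of $\phi(z,u)-\phi(z',u)$ in $u$ is $\ll|z-z'|$. By \eqref{curv} and the choice of $\delta$, one of the first two derivatives is $\gg|z-z'|$ in absolute value throughout $[-\delta,\delta]$. Therefore
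$$\int_{-\delta}^\delta A(u)e^{it(\phi(z,u)-\phi(z',u))}du\ll\frac{\|A\|_\infty+\|A'\|_\infty}{(1+t|z-z'|)^{1/2}}.$$
Opening the square, we get $\int|P|^2\ll s(\mathcal Y)$. Differentiating $P$ introduces the amplitudes $it\,\partial_u(\phi(z,u)-\phi(w,u))$, which are $O(t\ell)$ together with their derivatives. So $\int|P'|^2\ll(t\ell)^2s(\mathcal Y)$. The lemma follows from \eqref{dual} by duality.
\end{proof}

\subsection{Proof of Theorem \ref{restr}}
If $t\leq1/\delta$, then $F\ll1$, while $|\cZ|\ll H$ by \eqref{pairs}. So assume $t>1/\delta$. Call the numbers $2^j/t$ with $j\geq0$ \emph{scales}, and let $\ell_0$ be the largest scale not exceeding
$$\min\big(\delta,\max(1/t,(t/H^2)^{1/3})\big).$$
Then
\begin{equation}\label{balance}
t/\ell_0+H(t\ell_0)^{1/2}\ll H+H^{2/3}t^{2/3}+t.
\end{equation}

Say that $z\in\cZ$ is \emph{crowded} at scale $\ell$ if $B(z,\ell)$ contains at least $(t\ell)^{1/2}$ points of $\cZ$ other than $z$. For each scale $\ell\leq\ell_0$, let $\cZ_\ell$ be the set of points which are crowded at scale $\ell$ and at no smaller scale. Let $\cZ_\infty$ be the set of the remaining points. Let $p_\ell(w)$ be the number of ordered pairs of distinct points of $\cZ$ in $B(w,2\ell)$. By \eqref{pairs},
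\begin{equation}\label{pl}
\int_{\R^2} p_\ell(w)\,dw\ll H^2\ell^4.
\end{equation}

\textbf{Case 1:} \emph{the set $\cZ_{1/t}$.} Let $m(w)$ be the number of its points in $B(w,1/t)$. If $m(w)\geq1$, then $B(w,2/t)$ contains at least $\max(m(w),2)$ points of $\cZ$. Hence $m^2\leq2p_{1/t}$. Lemma \ref{local} for a single point gives $|F(z)|^2\ll\cE_{1/t}(w)$ whenever $|z-w|\leq1/t$. Averaging over $w$ and using \eqref{pl}, we find
$$\sum_{z\in\cZ_{1/t}}|F(z)|^2\ll t^2\int_Bm\,\cE_{1/t}\ll H(\log t)^{1/2}.$$

\textbf{Case 2:} \emph{the other sets.} Let $\cZ'=\cZ_\ell$ with $1/t<\ell\leq\ell_0$, or let $\cZ'=\cZ_\infty$ and $\ell=\ell_0$. Let $\Omega'\subset B$ be the union of the discs $B(z,\ell/4)$ with $z\in\cZ'$. For $w\in\Omega'$ the set $\mathcal Y=\cZ'\cap B(w,\ell/4)$ has diameter at most $\ell/2$. Its points are not crowded at any scale up to $\max(\ell/2,1/t)$. Each such scale contributes $O(1)$ to $s(\mathcal Y)$, so $s(\mathcal Y)\ll\log t$. Integrating Lemma \ref{local} over $w$ and applying Cauchy--Schwarz, we obtain
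\begin{equation}\label{integrated}
\sum_{z\in\cZ'}|F(z)|^2\ll\frac{t\log t}{\ell}\int_{\Omega'}\cE_\ell\ll(\log t)^{3/2}\,\frac t\ell\,|\Omega'|^{1/2}.
\end{equation}

For $\cZ_\infty$ this is $\ll(\log t)^{3/2}t/\ell_0$. For $\cZ_\ell$, crowding at scale $\ell$ gives $p_\ell\geq t\ell$ on $\Omega'$. Then $|\Omega'|\ll H^2\ell^3/t$ by \eqref{pl}, and \eqref{integrated} is $\ll(\log t)^{3/2}H(t\ell)^{1/2}$. Summing this geometric series over $\ell\leq\ell_0$ and using \eqref{balance} completes the proof. \qed

\section{A uniform bound for theta series}\label{large}
In this section we prove Proposition \ref{propB}. Throughout, $t\geq|D|$, so that $X\ll t^2$, and $\chi$ is primitive with $\chi^2\neq1$. Put $x_0=t/(2\pi X)$. Let $m_0$ be a large absolute constant, and let $N$ be the least positive multiple of $|D|$ with $Nx_0\geq m_0$. Then $N\ll|D|+X/t\preceq|D|$.

\subsection{Theta series}
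By theorems of Hecke and Maass, $L_K(s,\chi)$ is the $L$-function of a cuspidal newform $\theta_\chi$ of level $|D|$ and character $\chi_D=(\frac D\cdot)$. It is holomorphic of weight one if $D<0$, and a Maass form of weight zero and eigenvalue $1/4$ if $D>0$. Let $f_\chi$ be its lift to $G$. For $n\geq1$,
$$\int_0^1f_\chi(n(x)g)e(-nx)\,dx=\lambda_\chi(n)n^{-1/2}W(a(n)g),$$
where $W$ is a smooth function depending only on the sign of $D$. Here $W(a(y))$ equals $y^{1/2}e^{-2\pi y}$ or $y^{1/2}K_0(2\pi y)$, and so is positive.

The forms $f_\chi$ and $f_{\chi'}$ are orthogonal unless $\chi'=\chi^{\pm1}$. By the Rankin--Selberg method, the mean value of $|f_\chi|^2$ is a fixed multiple of the residue of $\sum_n\lambda_\chi(n)^2n^{-s}$ at $s=1$. Apart from the Euler factors at $p\mid D$, this series is $\zeta_K(s)L_K(s,\chi^2)/\zeta(2s)$. The residue is therefore $\ll|D|^\eps$, and
\begin{equation}\label{norm}
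\int_{\Gamma_0(N)\backslash G}|f_\chi|^2dg\preceq N.
\end{equation}
We normalize Haar measure by $dg=y^{-2}dx\,dy\,du$ for $g=n(x)a(y)\bar n(u)$.

\subsection{Reduction to a Poincar\'e series}
Fix a smooth $w\geq0$, supported in $[1,2]$ and not identically zero. As $U\to\infty$, the function
$$V_U(\xi)=\iint W\big(a(\xi y)\bar n(u/U)\big)w(y)w(u)\,\frac{dy}y\,du$$
converges on $[1,2]$, with all its derivatives, to a positive function. We take
$$U=U_0(t/|D|)^{2/3}$$
with $U_0$ a large absolute constant. Then $V_1=V/V_U$ has bounded derivatives. Put
$$\omega(x)=\int_0^\infty\xi^{it}V_1(\xi/X)e(-\xi x)\,d\xi.$$
The Fourier expansion of $f_\chi$ and Fourier inversion give
\begin{equation}\label{period}
S_\chi(X)=\iiint f_\chi\big(n(x)a(y)\bar n(u)\big)\,\omega(x)\,yw(Xy)\,Uw(Uu)\,\frac{dx\,dy\,du}{y^2}.
\end{equation}

Let $\mathcal I=[x_0/4,2x_0]$. For $x\notin\mathcal I$, integration by parts gives $\omega(x)\ll X(t+X|x|)^{-10}$. The Fourier expansion shows that $f_\chi\ll X$ in \eqref{period}. So we may restrict to $x\in\mathcal I$ with an error $O(t^{-7})$. For $x\in\mathcal I$, the substitution $\xi=t\eta/(2\pi x)$ gives
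$$\omega(x)=\Big(\frac t{2\pi x}\Big)^{1+it}\int e^{it(\log\eta-\eta)}V_1(x_0\eta/x)\,d\eta.$$
Applying the second derivative test to this integral and to its derivative in $x$, we get
\begin{equation}\label{omega}
\omega(x)=Xt^{-1/2}x^{-it}A(x),\qquad |A(x)|+|xA'(x)|\ll1.
\end{equation}

Define a function $\Psi$ on $G$ by
$$\Psi\big(n(x)a(y)\bar n(u)\big)=1_{\mathcal I}(x)\,\omega(x)\,yw(Xy)\,Uw(Uu),$$
and by $\Psi=0$ on matrices whose lower right entry is not positive. Let
$$P(g)=\sum_{\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(N)}\chi_D(d)\,\overline{\Psi(\gamma g)}.$$
Unfolding shows that $S_\chi(X)=\langle f_\chi,P\rangle+O(t^{-7})$. By Bessel's inequality and \eqref{norm},
\begin{equation}\label{bessel}
\sum_\chi|S_\chi(X)|^2\preceq1+N\sum_{\gamma\in\Gamma_0(N)}|I(\gamma)|,\qquad I(\gamma)=\int_G\Psi(\gamma g)\overline{\Psi(g)}\,dg.
\end{equation}

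\subsection{Proof of Proposition \ref{propB}}
Put $j=cx+d$. Only $j>0$ contributes to $I(\gamma)$, and then
$$\gamma\,n(x)a(y)\bar n(u)=n(\gamma x)\,a(y/j^2)\,\bar n(u+cy/j).$$
On the support of the integrand we therefore have
\begin{equation}\label{support}
x,\gamma x\in\mathcal I,\qquad 2^{-1/2}\leq j\leq2^{1/2},\qquad c\ll X/U.
\end{equation}
These conditions confine $x$ to an interval on which $j$ and $\gamma x$ are monotonic. The pair $(y,u)$ ranges over a set of area $1/(XU)$. Substitute $x=e^\sigma$ and use \eqref{omega} and $x\asymp t/X$. This gives
\begin{equation}\label{Igamma}
I(\gamma)\ll U\sup_{y,u}\Big|\int A_{y,u}(\sigma)e^{-it\beta(\sigma)}d\sigma\Big|,\qquad\beta(\sigma)=\log\frac{\gamma x}x,
\end{equation}
where the integral is over an interval of length $O(1)$, and $A_{y,u}$ has supremum and total variation $O(1)$.

\textbf{Case 1:} $c=0$. Then $\gamma=n(b)$ with $|b|\leq2x_0\ll t$. For $b=0$ we have $I(\gamma)\ll U$. For $b\neq0$ the derivative $\beta'=-b/(x+b)$ is monotonic and $|t\beta'|\gg X|b|\gg|b|$, so $I(\gamma)\ll U/|b|$. These matrices contribute $O(U\log t)$.

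\textbf{Case 2:} $c\neq0$. Put $m=|c|x_0$. By the choice of $N$ and by \eqref{support}, we have $m_0\leq m\ll t/U$. With $p=x/(j^2\cdot\gamma x)\asymp1$ we compute
$$\beta'=p-1,\qquad\beta''=p\,(1-p-2cx/j).$$
Since $m_0$ is large, $|\beta''|\asymp m$. Hence \eqref{Igamma} gives $I(\gamma)\ll U(tm)^{-1/2}$.

The identities $d=j-cx$ and $a=c\cdot\gamma x+1/j$ show that $|a|\asymp|d|\asymp m$. In particular $ad\neq0,1$. For $m$ in a dyadic range, $bc=ad-1$ is one of $O(m^2/N)$ non-zero multiples of $N$. By the divisor bound each multiple arises from $\preceq1$ matrices. Summing over dyadic ranges, these matrices contribute
$$\preceq\frac{U}{Nt^{1/2}}\Big(\frac tU\Big)^{3/2}=\frac t{NU^{1/2}}.$$

Inserting both cases into \eqref{bessel}, we conclude that
$$\sum_\chi|S_\chi(X)|^2\preceq NU+tU^{-1/2}\preceq|D|^{1/3}t^{2/3}.$$
This proves Proposition \ref{propB} and completes the proof of Theorem \ref{main}. \qed

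\section{Twists of cusp forms}
We end by proving Theorem \ref{RS}. For a single character we may average over the spectrum, and no stopping time is needed. Related first moments were used in the level aspect by Holowinsky and Templier \cite{HT}, and for trivial $\chi$ by Humphries and Radziwi\l\l\ \cite{HR}.

\begin{proof}[Proof of Theorem \ref{RS}]
Normalize $\|\varphi\|_2=1$ and take $t>0$, so that $t>2$. The formula of Waldspurger and Zhang \cite{Zh} (see also \cite{LMY}) gives
$$L(1/2,\varphi\times\theta_\chi)\asymp\frac{L(1,\mathrm{sym}^2\varphi)}{|D|^{1/2}}\,|\mathcal P|^2,\qquad\mathcal P=\sum_\fa\chi(\fa)\varphi(z_\fa),$$
and $L(1,\mathrm{sym}^2\varphi)\ll_\eps t^\eps$ by \cite[Theorem 8.3]{Iw}.

Fix $\eta(r)=\int\hat\eta(x)e^{irx}dx$, with $\hat\eta$ smooth, real, even and supported in $[-1/2,1/2]$, such that $\eta\geq0$ on $\R$ and $\eta(0)=1$. For $1/t\leq\ell\leq1$ put
$$h_\ell(r)=\big(\eta(\ell(r-t))+\eta(\ell(r+t))\big)^2.$$
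This function is non-negative on $\R\cup i\R$, and $h_\ell(t)\geq1$. Its inverse Selberg transform \cite[Section 1.8]{Iw}, as a function of hyperbolic distance $d$, is
$$k(d)=\frac1{4\pi}\int_\R P_{-1/2+ir}(\cosh d)\,h_\ell(r)\,r\tanh(\pi r)\,dr.$$
It vanishes for $d>\ell$, because $h_\ell$ has exponential type at most $\ell$. The bound $P_{-1/2+ir}(\cosh d)\ll(1+|r|d)^{-1/2}$ for $d\leq1$ gives $k(d)\ll(t/\ell)(1+td)^{-1/2}$. By the pre-trace formula \cite[Theorem 7.4]{Iw} and positivity,
$$|\mathcal P|^2\leq\sum_{\fa,\mathfrak b}\sum_{\gamma\in\Gamma}\big|k\big(d(z_\fa,\gamma z_{\mathfrak b})\big)\big|.$$

The distance $d$ between the roots in the upper half-plane of $Q,Q'\in\mathcal Q_D$ satisfies $\disc(Q-Q')=2|D|(\cosh d-1)$. So $O(h)$ terms have $d=0$, and by Lemma \ref{linnik} there are $\preceq|D|r^2$ terms with $0<d\leq r\leq1$. Summing dyadically, we obtain
$$L(1/2,\varphi\times\theta_\chi)\preceq t/\ell+|D|^{1/2}(t\ell)^{1/2}.$$
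The choice $\ell=\min\big(1,\max(1/t,(t/|D|)^{1/3})\big)$ finishes the proof.
\end{proof}

\end{document}
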